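\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\bfI}{\mathbf{I}}
\newcommand{\bfB}{\mathbf{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sv}{\mathsf{v}}
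\newcommand{\sw}{\mathsf{w}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Loc}{\operatorname{Loc}}
\newcommand{\Attr}{\operatorname{Attr}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\dten}{\otimes_{\mathrm{D}}}
\newcommand{\DD}{\Delta^{\mathrm{D}}}
\newcommand{\RMO}{\mathsf{R}^{\mathrm{MO}}}
\newcommand{\fml}[1]{[\![#1]\!]}

\title[Uniqueness of the $R$--matrix and stable envelopes]{Uniqueness of the $R$--matrix of the affine Yangian, and stable envelopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Appel, Gautam and Wendlandt constructed $R$--matrices on the category $\cO$ of an affine Yangian. They conjectured that these are unique up to a central factor, and that they agree with those of Maulik and Okounkov on the cohomology of quiver varieties. We prove both conjectures. We first classify all natural solutions of the intertwining and cabling equations, with no analytic hypothesis. It follows that each of the two meromorphic braidings is determined by its behaviour along a single ray. This behaviour involves a central factor of Stirling type. We show that the factor cannot be removed, which corrects the normalization in the existence theorem. In simply--laced type, we then identify the triangular factors of the $R$--matrix with stable envelopes.
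\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
Let $\g$ be an affine Kac--Moody algebra and $Y=Y_\hbar(\g)$ its Yangian. Two constructions produce solutions of the quantum Yang--Baxter equation
\begin{equation}\label{qybe}\tag{QYBE}
\RR_{12}(s_1)\RR_{13}(s_1+s_2)\RR_{23}(s_2)=\RR_{23}(s_2)\RR_{13}(s_1+s_2)\RR_{12}(s_1)
\end{equation}
on representations of $Y$. The first is due to Maulik and Okounkov \cite{MO}. It uses stable envelopes, and applies to the equivariant cohomology of quiver varieties when $\g$ is simply--laced. The second is algebraic, and is due to Appel, Gautam and Wendlandt. Their main theorem \cite[Thm.~2.2]{AGW} attaches two solutions
\[
\RR^{\eta}(s)=\RR^+(s)\,\RR^{0,\eta}(s)\,\RR^-(s),\qquad \eta\in\{\uparrow,\downarrow\},
\]
to every pair of representations in the category $\cO$ of $Y$.

That theorem asserts existence only, and comes with two conjectures. The first is that the solutions of the intertwining and cabling equations are unique up to a factor built from three central elements \cite[\S1.6, (F3)]{AGW}. The second is that the two constructions agree after normalization \cite[\S1.1]{AGW}. The aim of this paper is to strengthen the existence theorem to a classification, and to prove both conjectures.

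\subsection{}
In finite type, the uniqueness of the universal $R$--matrix is part of Drinfeld's theorem \cite{Dr}, and a proof is given in \cite[App.~B]{GTLW}. It concerns formal series with coefficients in the tensor square of the Yangian. It says nothing about corrections which decay faster than every power of $s$, or about natural operators which do not come from the algebra. Such operators do exist on $\cO$. Moreover, $\cO$ is not semisimple, so they cannot be controlled by looking at irreducible representations.

We determine all of them. Theorem~\ref{ssec:class} states that two natural solutions of the intertwining and cabling equations differ by a bicharacter of the group of $\ell$--weights modulo roots, where the $\ell$--weights may have nilpotent coefficients. The main step is that a weight vector of any representation becomes singular after tensoring with a suitable highest--weight vector. From this we derive an analytic uniqueness theorem (Theorem~\ref{ssec:mero}) and the first conjecture (Theorem~\ref{ssec:formal}).

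\subsection{}
The classification also shows that the statement of \cite[Thm.~2.2]{AGW} needs a correction. An $R$--matrix which is compatible with tensor products and with shifts cannot tend to the identity at infinity: at non--zero level, its logarithm must contain a term in $s\log s$. We therefore reconstruct $\RR^{0,\eta}(s)$ with a different regularization. The change is by a central factor, and does not affect the normalized rational $R$--matrices of \cite[Thm.~2.3]{AGW}.

\subsection{}
The second conjecture is Theorem~\ref{ssec:geom}, which matches the three factors of $\RR^\eta(s)$ one at a time. The twists $\RR^\pm(s)$ are given by stable envelopes, and $\RR^{0,\eta}(s)$ is a scalar times a ratio of Euler classes. The result holds on the entire cohomology and for all values of the framing parameters, whether or not the representation is of highest weight. It rests on a characterization of $\RR^-(s)$ by a polynomiality condition (Proposition~\ref{ssec:char}). As an application, we locate the poles of the normalized $R$--matrix in all weight spaces at once.

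\subsection{}
Several ideas used below come from earlier work. The factorization of the $R$--matrix and the formula for its abelian part originate in \cite{KT,GTL2,GTLW}, and we take the affine twist $\RR^-(s)$ from \cite{AGW}. A regularization by multiple Gamma functions, with the resulting logarithmic terms, is used for geometric $R$--matrices in \cite[Ch.~6, 16]{MO}. The group of $\ell$--weights modulo roots appears in the description of blocks for quantum affine algebras \cite{EM,CM}. That localization to fixed points produces the Drinfeld coproduct goes back to \cite{VV,N3}, and an algebraic analogue of stable envelopes was proposed by Hernandez \cite{He}.

Comparisons between algebraic and geometric quantum groups were obtained in \cite{Mc} in finite type, in \cite{SV,BD} through cohomological Hall algebras, and in \cite{Ne1,Zh} in $K$--theory. Coproducts and $R$--matrices for general quantum loop algebras are constructed in \cite{Ne2}. Our proofs do not use these results.

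As in \cite{AGW}, the types $\mathsf{A}_1^{(1)}$ and $\mathsf{A}_2^{(2)}$ are excluded, and the Yangian has a single parameter. We do not treat the second parameter available in type $\mathsf{A}_n^{(1)}$.

\section{Main results}\label{sec:main}

In this section we define the objects to be classified and state our four theorems.

\subsection{}\label{ssec:setup}
Let $\g$ be affine, not of type $\mathsf{A}_1^{(1)}$ or $\mathsf{A}_2^{(2)}$, and fix $\hbar\in\C^\times$. For $V\in\cO$, let $V(s)$ be the pull--back of $V$ by the shift automorphism $\tau_s$. We write $V_1\otimes V_2$ for the tensor product of Guay, Nakajima and Wendlandt \cite{GNW}. The action of $Y$ on $V_1(s)\otimes V_2$ is polynomial in $s$. Unless we say otherwise, analytic statements about operators are meant on each weight space.

Let $\Bbbk$ be a field containing $\C(s)$. An \emph{$R$--matrix over $\Bbbk$} is a family of invertible $\Bbbk$--linear operators $\RR_{V_1,V_2}$ on $V_1\otimes V_2\otimes\Bbbk$, natural in $V_1,V_2\in\cO$, such that:
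\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} $(1\,2)\circ\RR_{V_1,V_2}\colon V_1(s)\otimes V_2\to V_2\otimes V_1(s)$ is $Y$--linear;
\item\label{R2} $\RR_{V_1\otimes V_2,V_3}=\RR_{V_1,V_3}\RR_{V_2,V_3}$ and $\RR_{V_1,V_2\otimes V_3}=\RR_{V_1,V_3}\RR_{V_1,V_2}$.
\end{enumerate}
A \emph{meromorphic braiding} is an $R$--matrix over the field of meromorphic functions on $\C$ which also satisfies
\begin{enumerate}[label=(R\arabic*),start=3]
\item\label{R3} $\RR_{V_1(a),V_2(b)}(s)=\RR_{V_1,V_2}(s+a-b)$ for all $a,b\in\C$.
\end{enumerate}
Together, these are the properties (2)--(4) of \cite[Thm.~2.2]{AGW}. They imply \eqref{qybe}.

\subsection{Classification}\label{ssec:class}
Let $(b_{ij})_{i,j\in\bfI}$ be the symmetrized Cartan matrix of $\g$, and put
\[
g_{ij}(u)=\frac{u+\hbar b_{ij}/2}{u-\hbar b_{ij}/2}.
\]
Let $Y^0\subset Y$ be the commutative subalgebra generated by the Cartan subalgebra $\h$ and the coefficients of the currents $\xi_i(u)$.

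Let $A$ be a finite--dimensional commutative $\C$--algebra. An \emph{$A$--valued $\ell$--weight} is an algebra homomorphism $\Psi\colon Y^0\to A$ with $\Psi(\h)\subset\C$ whose components $\Psi_i(u)=\Psi(\xi_i(u))$ are rational. These form an abelian group, in which components are multiplied and restrictions to $\h$ are added. For $i\in\bfI$ and $a\in A$, the \emph{root} $\sA_{i,a}$ is the $\ell$--weight which equals $\alpha_i$ on $\h$ and has components $g_{ij}(u-a)$, $j\in\bfI$.

A \emph{bicharacter over $\Bbbk$} assigns an element $\omega(\Psi,\Psi')\in(A\otimes\Bbbk)^\times$ to every $A$ and every pair of $A$--valued $\ell$--weights. We require it to be compatible with algebra homomorphisms $A\to A'$, to be multiplicative in each argument, and to equal $1$ if either argument is a root. It acts on $V_1[\mu_1]\otimes V_2[\mu_2]\otimes\Bbbk$, by taking $A$ to be the image of $Y^0\otimes Y^0$ and $\Psi,\Psi'$ to be the actions on the two factors.

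\begin{thm}
Let $\RR$ be an $R$--matrix over $\Bbbk$. Every bicharacter over $\Bbbk$ commutes with $Y\otimes Y$, and $\omega\mapsto\RR\cdot\omega$ is a bijection from the group of bicharacters over $\Bbbk$ to the set of all $R$--matrices over $\Bbbk$.
\end{thm}

\subsection{Meromorphic $R$--matrices}\label{ssec:mero}
Let $\delta=\sum_ia_i\alpha_i$ be the minimal imaginary root. Write $\log\xi_i(u)=\hbar\sum_rt_{i,r}u^{-r-1}$ and $\cC_r=\sum_ia_it_{i,r}$. The elements $\cC_0,\cC_1$ are central. Put $\ve=1$ if $\eta=\uparrow$ and $\ve=-1$ if $\eta=\downarrow$, and define
\[
E^\eta(s)=\exp\frac{\kappa}{\hbar}\Big(\cC_0\otimes\cC_0\,\big(s\log\tfrac{\ve s}{\hbar}-s\big)+(\cC_1\otimes\cC_0-\cC_0\otimes\cC_1)\log\tfrac{\ve s}{\hbar}\Big).
\]
Here $\log$ is the principal branch, and $\kappa\neq0$ is the constant of Lemma~\ref{ssec:qcartan}.

\begin{thm}\hfill
\begin{enumerate}[font=\upshape]
\item For each $\eta\in\{\uparrow,\downarrow\}$, there is a unique meromorphic braiding $\RR^\eta$ such that $E^\eta(s)^{-1}\RR^\eta(s)\to\Id$ as $s\to\infty$ along the ray $\ve\hbar\R_{>0}$.
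\item $\RR^\eta(s)$ is holomorphic and invertible for $\ve\Re(s/\hbar)\gg0$, and $\RR^\uparrow(s)^{-1}=\RR^\downarrow_{21}(-s)$.
\item The functions $E^\eta(s)^{-1}\RR^\eta(s)$ have a common asymptotic expansion $\widehat\RR(s)=\Id+O(s^{-1})$. It is valid in every sector $|\arg(\ve s/\hbar)|\leq\theta$ with $\theta<\pi$.
\item No meromorphic braiding tends to $\Id$ along either of the two rays.
\end{enumerate}
\end{thm}

\begin{rem}
By (4), the properties (1)--(4) of \cite[Thm.~2.2]{AGW} cannot hold together. The gap is in \cite[Cor.~7.7]{AGW}: the two central terms removed there are not compatible with shifts. The operators built in \cite{AGW} differ from $\RR^\eta$ by a central factor (Remark~\ref{ssec:R0}), so they do satisfy \ref{R1} and \eqref{qybe}. None of the results we quote from \cite{AGW} depends on that corollary.
\end{rem}

\subsection{Formal $R$--matrices}\label{ssec:formal}
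By a \emph{formal $R$--matrix} we mean an $R$--matrix over $\C(\!(s^{-1})\!)$ which acts on tensor products of top weight spaces through a fixed series in $1+s^{-1}(Y^0\otimes Y^0)\fml{s^{-1}}$. Here $V[\lambda]$ is the top weight space of $V$ if all weights of $V$ are $\leq\lambda$. This condition holds automatically for an $R$--matrix given by a series in $1+s^{-1}Y^{\otimes2}\fml{s^{-1}}$, and for the formal products $\RR^+\RR^0\RR^-$ of \cite{AGW}.

Let $\fz\subset Y$ be the span of $\cC_0$, $\cC_1$ and the central element in $\cC_2+\h$, which is unique modulo $\cC_0$.

\begin{thm}
The formal $R$--matrices are exactly the series
\[
\widehat\RR(s)\exp X(s),\qquad X(s)\in s^{-1}(\fz\otimes\fz)\fml{s^{-1}}.
\]
None of them satisfies \ref{R3}, and none is given by an element of $Y^{\otimes2}\fml{s^{-1}}$.
\end{thm}

The first assertion is the uniqueness conjecture of \cite{AGW}, where the factor is written $\exp(Xs^{-1})$. It shows that $X$ must be allowed to be a power series in $s^{-1}$. The last assertion confirms, in affine type, the expectation of \cite[\S1.3]{AGW} that there is no universal $R$--matrix in Drinfeld's sense.

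\subsection{Geometric $R$--matrices}\label{ssec:geom}
Assume that $\g$ is simply--laced. Let $F(\sw;\sa)\in\cO$ be the equivariant cohomology of the quiver varieties with framing $\sw$, specialized at an arbitrary point $\sa=(\sa_p)$ of the Lie algebra of the framing torus. Put $F_k=F(\sw^k;\sa^k)$ for $k=1,2$. The stable envelopes for the two chambers are maps
\[
\Stab_{12}(s),\ \Stab_{21}(s)\colon F_1\otimes F_2\to F(\sw^1+\sw^2;\sa^1+s,\sa^2),
\]
and the Maulik--Okounkov $R$--matrix is $\RMO(s)=\Stab_{21}(s)^{-1}\Stab_{12}(s)$. Our conventions, including the polarization, are given in Sections \ref{ssec:quiver}--\ref{ssec:stab}. There we also define $\Loc_{12}$, the restriction to fixed points divided by an Euler class.

\begin{thm}\hfill
\begin{enumerate}[font=\upshape]
\item $\RR^-_{F_1,F_2}(s)=\Loc_{12}\circ\Stab_{12}(s)$, and $\Stab_{12}(s)$ is $Y$--linear on $F_1(s)\otimes F_2$.
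\item Let $\mathfrak f^\eta(s)$ be the eigenvalue of $\RR^\eta_{F_1,F_2}(s)$ on $1\otimes1$. Then
\[
\RR^\eta_{F_1,F_2}(s)=\mathfrak f^\eta(s)\,\RMO(s),\qquad\eta\in\{\uparrow,\downarrow\}.
\]
The same holds for the operators constructed in \cite{AGW}.
\item In every weight space, the poles of $\mathfrak f^\eta(s)^{-1}\RR^\eta_{F_1,F_2}(s)$ lie in the union of the sets $\sa^2_{p'}-\sa^1_p-\frac\hbar2\Z_{\geq2}$. Thus $\RR^\uparrow_{F_1,F_2}(s)$ is holomorphic on a half--plane which does not depend on the weight.
\end{enumerate}
\end{thm}

By naturality, part (3) also applies to subquotients of $F_1$ and $F_2$.

\subsection{Outline of the paper}
Section~\ref{sec:Y} collects the facts we need about $Y$ and $\cO$. Theorem~\ref{ssec:class} is proved in Section~\ref{sec:class}, and Theorems \ref{ssec:mero} and \ref{ssec:formal} in Section~\ref{sec:unique}. Section~\ref{sec:geom} contains the proof of Theorem~\ref{ssec:geom}.

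\section{The affine Yangian and its representations}\label{sec:Y}

In this section we fix notation, state the results of \cite{AGW} that we use, and prove some preliminary lemmas.

\subsection{The Yangian}\label{ssec:yangian}
Let $h_i\in\h$ and $\alpha_i\in\h^*$ be the simple coroots and roots, $\sQ_+=\sum_i\Z_{\geq0}\alpha_i$, and $d_i=b_{ii}/2$. The algebra $Y$ is generated by $\h$ and elements $\xi_{i,r},x^\pm_{i,r}$, for $i\in\bfI$ and $r\geq0$, subject to the relations (Y1)--(Y6) of \cite[\S3.2]{AGW}. Put
\[
\xi_i(u)=1+\hbar\sum_r\xi_{i,r}u^{-r-1},\qquad x^\pm_i(u)=\hbar\sum_rx^\pm_{i,r}u^{-r-1}.
\]
For $y\in\{\xi_i,x_i^\pm\}$ and a polynomial $f(v)=\sum_rf_rv^r$, we write $y[f]=\sum_rf_ry_r$. The shift $\tau_s$ fixes $\h$ and sends $y[f(v)]$ to $y[f(v+s)]$.

Each of the relations (Y4) and (Y6) involves only the $x^+$ or only the $x^-$, and at most two indices. We do not need their form. The other relations say that $Y^0$ is commutative, that $\xi_{i,0}=d_ih_i$, that $x^\pm_{i,r}$ has weight $\pm\alpha_i$, and that
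\begin{align}
\xi_i(u)\,x_j^\pm[f]\,\xi_i(u)^{-1}&=x_j^\pm\big[g_{ij}(u-v)^{\pm1}f\big],\label{eq:xi}\\
\big[x_i^+[f],x_j^-[f']\big]&=\delta_{ij}\,\xi_i[ff'].\label{eq:pm}
\end{align}
Let $t_i(u)=\log\xi_i(u)$ and $\Xi_i(z)=\hbar\sum_rt_{i,r}z^{r+1}/r!$. A factor $(u-a)/(u-c)$ of $\xi_i(u)$ contributes $e^{cz}-e^{az}$ to $\Xi_i(z)$. Throughout, $q=e^{\hbar z/2}$ and $M_{ij}=q^{b_{ij}}-q^{-b_{ij}}$. Then \eqref{eq:xi} is equivalent to
\begin{equation}\label{eq:Xi}
\big[\Xi_i(z),x_j^\pm[f]\big]=\pm M_{ij}\,x_j^\pm[e^{vz}f],
\end{equation}
and $\tau_a\Xi_i(z)=e^{az}\Xi_i(z)$.

\subsection{The $q$--Cartan matrix}\label{ssec:qcartan}
Let $\bfB(q)=M/(q-q^{-1})$. By \cite[Lemma~7.4]{AGW}, the zeros of $\det\bfB(q)$ have modulus one, and its order of vanishing at $q=1$ is two. Put $C=M^{-1}$ and $m=\det M=\sum_nm_nq^n$.

\begin{lem}
The entries of $C$ lie in $\Z(\!(q^{-1})\!)$, and $m$ divides $(q^N-1)^k$ in $\Z[q^{\pm1}]$ for some $N,k\geq1$. Moreover, there is a constant $\kappa\neq0$ such that $C_{ij}=\kappa a_ia_j(\hbar z)^{-3}+O(z^{-1})$ near $z=0$.
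\end{lem}

\begin{proof}
For $i\neq j$ we have $|b_{ij}|\leq\max(d_i,d_j)<d_i+d_j$. Hence the diagonal term of $\det M$ has larger degree than all the others, and $m$ has leading coefficient $1$. The first two claims follow, the second by Kronecker's theorem. For the last, note that $C$ is odd in $z$, and that the adjugate of $\bfB(1)$ is a non--zero multiple of $(a_ia_j)$.
\end{proof}

\subsection{Triangular decomposition}\label{ssec:triang}
Let $Y^\pm$ be generated by the $x^\pm_{i,r}$. Let $\ft'$ be the span of the $t_{i,r}$, and $\ft=\h+\ft'$. We sketch the standard reduction of the next lemma to finite type.

\begin{lem}
The elements $t_{i,r}$, $r\geq1$, together with a basis of $\h$, generate $Y^0$ freely as a commutative algebra. The multiplication $Y^-\otimes Y^0\otimes Y^+\to Y$ is bijective.
\end{lem}

\begin{proof}
Let $\widetilde Y$ be defined by omitting (Y4) and (Y6). By the diamond lemma, $\widetilde Y=\widetilde Y^-\otimes\widetilde Y^0\otimes\widetilde Y^+$, with $\widetilde Y^\pm$ free and $\widetilde Y^0$ polynomial. Indeed, the only non--trivial overlap is $x^+tx^-$, and it resolves because the derivations \eqref{eq:Xi} respect \eqref{eq:pm}.

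For $i\neq j$, let $I^\pm_{ij}\subset\widetilde Y^\pm$ consist of the polynomials in the $x^\pm_{i,r},x^\pm_{j,r}$ which vanish in the Yangian of the subdiagram $\{i,j\}$. These spaces generate the kernel of $\widetilde Y\to Y$. The subdiagram is of finite type, so its PBW theorem \cite{Le} gives $[I^\pm_{ij},x^\mp_{k,r}]\subset\widetilde Y^0I^\pm_{ij}$ for all $k$. Its Cartan matrix is invertible, so each $t\in\ft$ acts on $x^\pm_i,x^\pm_j$ as some combination of the $t_{i,r},t_{j,r}$ does. Thus $\ad t$ preserves $I^\pm_{ij}$. The kernel is therefore $I^-\widetilde Y^0\widetilde Y^++\widetilde Y^-\widetilde Y^0I^+$, where $I^\pm$ is the ideal of $\widetilde Y^\pm$ generated by the $I^\pm_{ij}$.
\end{proof}

In particular, $Y^0=S(\ft)$. The product of $\ell$--weights is the sum of their restrictions to $\ft$, and a $\C$--valued $\ell$--weight can take any prescribed values on a finite--dimensional subspace of $\ft$.

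\subsection{The space $\fz$}\label{ssec:z}
For $t\in\ft$, the value $\sA_{j,v}(t)$ is a polynomial in $v$, and $[t,x_j^\pm[f]]=\pm x_j^\pm[\sA_{j,v}(t)f]$.

\begin{lem}
The common kernel in $\ft$ of all roots is $\fz$, and $\ft=\ft'+\fz$.
\end{lem}

\begin{proof}
Consider the map $\ft\to\C[v]^\bfI$ given by $t\mapsto(\sA_{j,v}(t))_j$. Identify $\ft'$ with $\C[v]^\bfI$ by sending $t_{i,r}$ to $v^r$ in position $i$. By \eqref{eq:Xi}, the map is given on $\ft'$ by the matrix $M/\hbar z$, with $z=\partial_v$. Its determinant vanishes to order two at $z=0$. The Smith normal form over $\C\fml{z}$ shows that this operator is surjective, with a two--dimensional kernel. Since $\dim\ft/\ft'=1$, the kernel in $\ft$ has dimension three and is not contained in $\ft'$. It contains $\fz$, by \cite[\S3.8, \S5.1]{AGW}.
\end{proof}

\subsection{Highest--weight representations}\label{ssec:hw}
The category $\cO$ consists of the $Y$--modules which are sums of finite--dimensional $\h$--weight spaces, with weights in finitely many sets $\lambda-\sQ_+$. The currents $\xi_i(u),x_i^\pm(u)$ are rational on each weight space of $V\in\cO$ \cite[Prop.~3.6]{GTL1}. Let $\sigma(V)\subset\C$ be the countable set of all their poles. On a given weight space, $x_i^\pm[f]$ depends only on $f$ modulo the denominator of $x_i^\pm(u)$. It is therefore defined for every rational $f$ which is regular on $\sigma(V)$. A vector is \emph{singular} if it is killed by all $x^+_{i,r}$.

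Let $\Psi$ be an $A$--valued $\ell$--weight. Induce $A$ from $Y^0Y^+$ to $Y$, with the $x^+_{i,r}$ acting by zero, and let $L(\Psi)$ be the quotient by the largest submodule which meets $A$ trivially. By Lemma~\ref{ssec:triang}, its top weight space is $A$. It has no other singular vectors, and $A$ acts on it by endomorphisms. We write $1_\Psi$ for the vector $1\in A\subset L(\Psi)$. The following is a variant of results in \cite[\S3]{GTL1}.

\begin{lem}
Let $\Gamma\subset\C$ be stable under translation by $\pm\hbar/2$ and contain the poles of all $\Psi_i(u)$. Then $L(\Psi)\in\cO$ and $\sigma(L(\Psi))\subset\Gamma$.
\end{lem}

\begin{proof}
Let $L_n$ be the sum of the weight spaces at height $n$ below the top. We claim that $\dim L_n<\infty$, and that there is a non--zero polynomial $P$ with roots in $\Gamma$ such that
\[
\xi_i[Pf]L_n=x_i^+[Pf]L_n=x_i^-[Pf]L_{n-1}=0\qquad\text{for all }i,f.
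\]
This is clear for $n=0$. If it holds for $n$, then \eqref{eq:pm} shows that $x_i^-[Pf]L_n$ consists of singular vectors, and so vanishes. Hence $\dim L_{n+1}<\infty$. The same relation gives $x_i^+[Pf]L_{n+1}=0$. By \eqref{eq:xi}, $\xi_i(u)$ is rational on $L_{n+1}$ with poles in $\Gamma$. So the claim holds for $n+1$, with a multiple of $P$.
\end{proof}

\subsection{Tensor products}\label{ssec:tensor}
A superscript $(k)$ indicates the tensor factor on which an operator acts. If $\sigma(V_1)\cap\sigma(V_2)=\emptyset$, the Drinfeld tensor product $V_1\dten V_2$ is defined by letting $\ft$ act primitively, and by
\begin{equation}\label{eq:drinfeld}
x_i^+[f]\mapsto x_i^{+(1)}[f]+x_i^{+(2)}\big[\xi_i^{(1)}f\big],\qquad
x_i^-[f]\mapsto x_i^{-(1)}\big[\xi_i^{(2)}f\big]+x_i^{-(2)}[f],
\end{equation}
where $\xi_i=\xi_i(v)$; see \cite{GTL2} and \cite[\S4.4]{AGW}. Let $\Delta_s$ and $\DD_s$ denote the actions of $Y$ on $V_1(s)\otimes V_2$ and $V_1(s)\dten V_2$. The latter is rational in $s$.

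An operator on $V_1\otimes V_2$ is \emph{unitriangular} if it has the form $\sum_{\beta\in\sQ_+}S_\beta$, where $S_\beta$ has weight $(-\beta,\beta)$ and $S_0=\Id$. Such an operator is unipotent on each weight space.

\begin{thm}[{\cite[Thms.~6.1, 6.2]{AGW}}]
For $V_1,V_2\in\cO$, there is a unique rational, unitriangular operator $\RR^-(s)=\RR^-_{V_1,V_2}(s)$ such that $\RR^-(\infty)=\Id$ and
\[
\RR^-(s)\Delta_s(y)=\DD_s(y)\RR^-(s)\qquad\text{for all }y\in Y.
\]
It is natural, and satisfies \ref{R3} and the cocycle equation
\[
\RR^-_{V_1(a)\dten V_2,V_3}(b)\,\RR^-_{V_1,V_2}(a)=\RR^-_{V_1,V_2(b)\dten V_3}(a+b)\,\RR^-_{V_2,V_3}(b).
\]
The Taylor coefficients of $\RR^-(s)_\beta$ at $\infty$ are given by elements of $Y^-\otimes Y^+$. If $\beta$ is a real root, the coefficient of $s^{-1}$ is $\hbar$ times the canonical element of $\g_{-\beta}\otimes\g_\beta$.
\end{thm}

We put $\RR^+(s)=\RR^-_{21}(-s)^{-1}$. Note that $\Delta_s=\DD_s$ on $Y^0$ when restricted to a product of top weight spaces.

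\subsection{Regularity of the twist}\label{ssec:reg}
Let $\Theta$ be a $\C$--valued $\ell$--weight and $L=L(\Theta)$. Let $1^*\colon L\to\C$ be the coefficient of $1_\Theta$.

\begin{lem}
Let $V\in\cO$.
\begin{enumerate}[font=\upshape]
\item The map $1^*\otimes\Id\colon L\otimes V\to V$ commutes with $Y^-$.
\item If $\sigma(L)\cap\sigma(V)=\emptyset$, then $\RR^-_{L,V}(s)$ is regular at $s=0$, and gives an isomorphism $L\otimes V\to L\dten V$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $(1^*\otimes\Id)S=1^*\otimes\Id$ for every unitriangular $S$. Therefore
\begin{equation}\label{eq:top}
(1^*\otimes\Id)\Delta_s(y)=(1^*\otimes\Id)\DD_s(y)\RR^-(s).
\end{equation}
Part (1) follows from this and \eqref{eq:drinfeld}.

For (2), choose a homogeneous basis $\{\phi\}$ of the graded dual of $L$. Since $L$ has no singular vectors below the top, each $\phi$ equals $1^*\circ y_\phi$ for a homogeneous $y_\phi\in Y^+$. Define an operator $\Phi(s)$ on $L\otimes V$ by
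\[
(\phi\otimes\Id)\Phi(s)=(1^*\otimes\Id)\DD_s(\tau_{-s}y_\phi).
\]
By \eqref{eq:drinfeld}, it is unitriangular and regular at $s=0$, and hence so is its inverse. By \eqref{eq:top}, $\Phi(s)\RR^-(s)$ is polynomial in $s$.
\end{proof}

\section{Classification of $R$--matrices}\label{sec:class}

In this section we prove Theorem~\ref{ssec:class}. Let $U_{V_1,V_2}$ be a natural family of invertible operators over $\Bbbk$. We call it a \emph{central factor} if it commutes with $Y\otimes Y$ and satisfies \ref{R2}. We show first that $R$--matrices differ exactly by central factors, and then that central factors are the same as bicharacters.

\subsection{The ratio of two $R$--matrices}\label{ssec:ratio}

\begin{lem}
Let $\RR$ be an $R$--matrix over $\Bbbk$. Then $\RR U$ is an $R$--matrix if and only if $U$ is a central factor.
\end{lem}

\begin{proof}
If $U$ commutes with $Y\otimes Y$, then $\RR U$ satisfies \ref{R1}. Conversely, assume that $\RR U$ satisfies \ref{R1}. Then $U^0=\RR^-U(\RR^-)^{-1}$ is an endomorphism of $V_1(s)\dten V_2$. Fix finitely many weight spaces. Let $P\in\C[u]$ be a common denominator of $x_i^\pm(u)$ and $\xi_i(u)^{\pm1}$ on the weight spaces of $V_1,V_2$ involved. The polynomials $P(u-s)$ and $P(u)$ are coprime over $\Bbbk$.

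The operator $U^0$ commutes with $t_i'(u-s)\otimes1+1\otimes t_i'(u)$. The two summands are rational in $u$, vanish at $\infty$ and have no common pole. So $U^0$ commutes with each of them, and hence with $\xi_i^{(1)}$ and $\xi_i^{(2)}$. By the Chinese remainder theorem, $f$ can be prescribed independently modulo $P(v-s)$ and $P(v)$. So $U^0$ commutes with each of the four summands in \eqref{eq:drinfeld}. Modulo $P(v)$, the inverse of the current $\xi_i^{(1)}(v)$ of $V_1(s)$ is a polynomial whose coefficients commute with $U^0$. Hence $U^0$ commutes with all $x_i^{+(2)}[f]$, and likewise with all $x_i^{-(1)}[f]$.

It follows that $U^0$ commutes with $\RR^-$, so that $U=U^0$. Finally, $\fz$ acts by module endomorphisms, so $U$ commutes with $\fz$ in each factor by naturality. By Lemma~\ref{ssec:z}, $U$ commutes with $Y\otimes Y$.

It remains to compare \ref{R2} for $\RR U$ and for $U$, when $U$ commutes with $Y\otimes Y$. Taking a matrix coefficient of $U_{13}$ in $V_1$ and applying a $\C$--linear form on $\Bbbk$ gives a $Y$--endomorphism of $V_3$. By naturality of $\RR$, the operator $U_{13}$ therefore commutes with $\RR_{23}$. In the same way it commutes with $\RR_{12}$. So the two conditions are equivalent.
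\end{proof}

\subsection{Bicharacters are central factors}\label{ssec:bichar}

\begin{lem}
Every bicharacter $\omega$ acts as a central factor, and is determined by this action.
\end{lem}

\begin{proof}
Consider finite--dimensional $Y^0$--modules on which $\h$ acts by scalars and the $\xi_i(u)$ are rational, with $\ft$ acting primitively on tensor products. By definition, $\omega$ acts on $H\otimes H'\otimes\Bbbk$ for any two such modules. This action is natural for $Y^0$--linear maps, and $\omega_{H_1\otimes H_2,H'}=\omega_{13}\omega_{23}$. We treat the first argument of $\omega$, the second being symmetric.

Let $P$ be the denominator of $x_i^\pm(u)$ on $V[\mu]$, and let $Y^0$ act on $\C[v]/(P)$ through $\sA_{i,v}^{\pm1}$. By \eqref{eq:xi}, the map
\[
\C[v]/(P)\otimes V[\mu]\to V[\mu\pm\alpha_i],\qquad f\otimes w\mapsto x_i^\pm[f]w,
\]
is $Y^0$--linear. Since $\omega$ is trivial on roots, it commutes with $x_i^\pm[f]$. Thus $\omega$ commutes with $Y\otimes Y$.

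To prove \ref{R2}, fix a weight space $W$ of $V_1\otimes V_2$. Choose $k$ so that $a^k\RR^-(a)^{\pm1}$ are regular at $a=0$ on $W$, and put $D=\C[\epsilon]/(\epsilon^{2k+1})$. The module $V_1(\epsilon)=V_1\otimes D$ lies in $\cO$. The operator $\epsilon^k\RR^-(\epsilon)$ on $W\otimes D$ intertwines the action of $Y^0$ on $V_1(\epsilon)\otimes V_2$ with the primitive one. Hence
\[
\epsilon^k\RR^-(\epsilon)\,\omega_{V_1(\epsilon)\otimes V_2,V_3}=\omega_{13}\omega_{23}\,\epsilon^k\RR^-(\epsilon)=\epsilon^k\RR^-(\epsilon)\,\omega_{13}\omega_{23}.
\]
Multiplying by $\epsilon^k\RR^-(\epsilon)^{-1}$ shows that $\epsilon^{2k}$ kills $\omega_{V_1(\epsilon)\otimes V_2,V_3}-\omega_{13}\omega_{23}$. So this difference vanishes modulo $\epsilon$, as required.

Finally, $\omega(\Psi,\Psi')$ is the image of $\omega(1_\Psi\otimes1_{\Psi'})$ under the multiplication $A\otimes A\to A$.
\end{proof}

\subsection{Singular vectors}\label{ssec:singular}
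For the rest of this section, $U$ is a central factor. Let $\Psi$ and $\Psi'$ be $\ell$--weights with values in $A$ and $A'$. By naturality, $U$ acts on the top weight space of $L(\Psi)\otimes L(\Psi')$ as multiplication by an element $U(\Psi,\Psi')\in(A\otimes A'\otimes\Bbbk)^\times$.

Let $\iota\colon A\to V$ and $\iota'\colon A'\to V'$ be $Y^0$--linear maps to objects of $\cO$. We are going to prove that
\begin{equation}\label{eq:star}
U_{V,V'}\circ(\iota\otimes\iota')=(\iota\otimes\iota')\circ U(\Psi,\Psi').
\end{equation}
Call $\iota$ \emph{singular} if its image consists of singular vectors.

\begin{lem}
The identity \eqref{eq:star} holds if $\iota$ and $\iota'$ are singular. In each argument, $U(\Psi,\Psi')$ is compatible with algebra homomorphisms, multiplicative, and trivial on roots.
\end{lem}

\begin{proof}
The graph of $\iota$ generates a submodule of $L(\Psi)\oplus V$, and is its top weight space. The same holds for $\iota'$. Naturality with respect to the projections of these submodules to the two summands gives \eqref{eq:star}.

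An algebra homomorphism $\varphi$ is a singular map from $A$ to $L(\varphi\circ\Psi)$, so \eqref{eq:star} gives compatibility with $\varphi$. If $\Psi^1,\Psi^2$ are $A$--valued, the top weight space of $L(\Psi^1)\otimes L(\Psi^2)$ is $A\otimes A$, with $\ell$--weight $(\Psi^1\otimes1)(1\otimes\Psi^2)$. We apply \eqref{eq:star} and \ref{R2} to it, and then the multiplication $A\otimes A\to A$. This gives $U(\Psi^1\Psi^2,\Psi')=U(\Psi^1,\Psi')U(\Psi^2,\Psi')$.

Now let $a\in A$, and let $P\in\C[v]$ be monic with $P(a)=0$. Choose a $\C$--valued $\ell$--weight $\Theta$ with $\Theta_i=1+1/P$. The top vector $w$ of $V=L(\Theta^{-1})\otimes L(\Theta)$ has trivial $\ell$--weight. Since $[t_{i,1},x_i^-[f]]=-2d_ix_i^-[vf]$, the polynomials $f$ with $x_i^-[f]w=0$ form a non--zero ideal $(P')$. By Lemma~\ref{ssec:reg}(1), we have $x_i^-[P']1_\Theta=0$. Then \eqref{eq:pm} shows that $P'\Theta_i$ is a polynomial, so $P$ divides $P'$.

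The map $f\mapsto x_i^-[f]w$ embeds $\C[v]/(P')$ in $V$ with $\ell$--weight $\sA_{i,v}^{-1}$, and it is singular by \eqref{eq:pm}. The operator $U$ fixes $w\otimes1_{\Psi'}$ and commutes with $x_i^-[f]\otimes1$. Hence $U(\sA_{i,v}^{-1},\Psi')=1$. Applying the homomorphism $v\mapsto a$ gives $U(\sA_{i,a},\Psi')=1$. The second argument is treated in the same way.
\end{proof}

\subsection{Arbitrary vectors}\label{ssec:arbitrary}

\begin{prop}
The identity \eqref{eq:star} holds for all $Y^0$--linear maps $\iota$ and $\iota'$.
\end{prop}

\begin{proof}
Fix $\iota'$, and assume that \eqref{eq:star} holds whenever $\iota$ is singular. We show that it then holds for all $\iota$. The proposition follows by applying this first to singular $\iota'$, and then with the two factors exchanged.

The image of $\iota$ lies in one weight space of $V$. Let $P$ be a monic common denominator of the $x_j^+(u)$ on it. Since $\sigma(V)$ is countable, there is $c\in\C$ such that $c+\frac\hbar2\Z$ does not meet $\sigma(V)$. Let $\Theta$ be a $\C$--valued $\ell$--weight with
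\[
\Theta_j(u)=P(u)/(u-c)^{\deg P}\qquad\text{for all }j\in\bfI,
\]
and put $L=L(\Theta)$. By Lemmas \ref{ssec:hw} and \ref{ssec:reg}, $L\dten V$ is defined, and $\RR^-(0)$ identifies it with $L\otimes V$. The operators $U_{L,V'}$ and $U_{V,V'}$ commute with $\RR^-(0)$. They also commute with each other, by the naturality argument of Section~\ref{ssec:ratio}. Therefore
\[
U_{L\dten V,V'}=U_{V,V'}\,U_{L,V'}.
\]

The map $a\mapsto1_\Theta\otimes\iota(a)$ from $A$ to $L\dten V$ has $\ell$--weight $\Theta\Psi$. It is singular, because \eqref{eq:drinfeld} gives
\[
x_j^+[f]\big(1_\Theta\otimes\iota(a)\big)=1_\Theta\otimes x_j^+[\Theta_jf]\,\iota(a)=0.
\]
We apply the assumption to this map and to the inclusion $\C1_\Theta\subset L$, and obtain
\[
U_{V,V'}\circ(\iota\otimes\iota')\circ U(\Theta,\Psi')=(\iota\otimes\iota')\circ U(\Theta\Psi,\Psi').
\]
By multiplicativity, this is \eqref{eq:star}.
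\end{proof}

\subsection{Proof of Theorem~\ref{ssec:class}}
For $A$--valued $\Psi,\Psi'$, let $\omega(\Psi,\Psi')$ be the image of $U(\Psi,\Psi')$ under $A\otimes A\to A$. This is a bicharacter by Lemma~\ref{ssec:singular}. Every weight vector of an object of $\cO$ is $\iota(1)$ for a suitable $\iota$, so $\omega$ acts as $U$ by Proposition~\ref{ssec:arbitrary}. Together with Lemmas \ref{ssec:ratio} and \ref{ssec:bichar}, this proves the theorem.\qed

\section{Construction and uniqueness of $\RR^\eta(s)$}\label{sec:unique}

In this section we construct the two meromorphic braidings, and deduce Theorems \ref{ssec:mero} and \ref{ssec:formal} from the classification.

\subsection{The kernel $K(z)$}\label{ssec:kernel}
Define
\[
K(z)=-\frac1z\sum_{i,j}C_{ij}\,\Xi_i(-z)\otimes\Xi_j(z)=\sum_{n\geq-2}K_nz^n,\qquad K_n\in\ft\otimes\ft.
\]
By Lemma~\ref{ssec:qcartan}, we have
\[
K_{-2}=\frac\kappa\hbar\,\cC_0\otimes\cC_0,\qquad K_{-1}=\frac\kappa\hbar\,(\cC_0\otimes\cC_1-\cC_1\otimes\cC_0).
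\]
Since $C$ is symmetric and odd, and $\tau_a\Xi_i(z)=e^{az}\Xi_i(z)$,
\begin{equation}\label{eq:Ksym}
K_{21}(-z)=K(z),\qquad(\tau_a\otimes\tau_b)K(z)=e^{(b-a)z}K(z).
\end{equation}
On a weight space, $t_i(u)$ converges near $\infty$. So $\Xi_i(z)$ is entire of exponential type, and $t_i(u)=\int\Xi_i(z)e^{-uz}\,dz/z$ along any ray on which $e^{-uz}$ decays fast enough. The function $K(z)$ is holomorphic for $\Re(\hbar z)\neq0$, and grows at most exponentially on closed subsectors of these two half--planes.

Let $\gamma$ be Euler's constant. For $\ve\Re(s/\hbar)\gg0$, integrate $K(z)e^{-sz}$ over the half--line $\ve\hbar z\geq e^{-\gamma}\epsilon$. As $\epsilon\to0$, the result is a linear combination of $\epsilon^{-1}$, $\log\epsilon$ and $1$, up to $o(1)$. Let $\Lambda^\eta(s)$ be the coefficient of $1$, that is, the Hadamard finite part. The finite parts for $z^{-1}e^{-sz}$ and $z^{-2}e^{-sz}$ are $-\log\frac{\ve s}\hbar$ and $s\log\frac{\ve s}\hbar-s$. Hence
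\begin{equation}\label{eq:Lambda}
\Lambda^\eta(s)=\log E^\eta(s)+\int_{\ve\hbar z>0}\big(K(z)-K_{-2}z^{-2}-K_{-1}z^{-1}\big)e^{-sz}\,dz.
\end{equation}

\subsection{The abelian $R$--matrix}\label{ssec:R0}

\begin{prop}
The function $\RR^{0,\eta}(s)=\exp\Lambda^\eta(s)$ extends meromorphically to $\C$. It satisfies \ref{R1}--\ref{R3} for the Drinfeld tensor product, and $\RR^{0,\uparrow}(s)^{-1}=\RR^{0,\downarrow}_{21}(-s)$. In every sector $|\arg(\ve s/\hbar)|\leq\theta<\pi$,
\[
\Lambda^\eta(s)-\log E^\eta(s)\sim\sum_{n\geq0}n!\,K_ns^{-n-1}.
\]
\end{prop}

\begin{proof}
The finite part depends only on the function $K(z)e^{-sz}$. So \ref{R3} and the unitarity relation follow from \eqref{eq:Ksym}. Property \ref{R2} holds because $\ft$ acts primitively.

By \eqref{eq:Xi},
\begin{align*}
\big[K(z),x_k^{\pm(1)}[f]\big]&=\pm z^{-1}x_k^{\pm(1)}\big[e^{-vz}\,\Xi_k^{(2)}(z)f\big],\\
\big[K(z),x_k^{\pm(2)}[f]\big]&=\mp z^{-1}x_k^{\pm(2)}\big[e^{vz}\,\Xi_k^{(1)}(-z)f\big].
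\end{align*}
These are regular at $z=0$. Integrating, we see that $\ad\Lambda^\eta(s)$ multiplies $f$ by $\pm t_k^{(2)}(v+s)$ in the first case, and by $\mp t_k^{(1)}(v-s)$ in the second. So $\Ad\RR^{0,\eta}(s)$ multiplies $f$ by $\xi_k^{(2)}(v+s)^{\pm1}$ and by $\xi_k^{(1)}(v-s)^{\mp1}$, respectively. In view of \eqref{eq:drinfeld}, this is \ref{R1}.

By unitarity, it is enough to continue $\RR^{0,\uparrow}$. For any $N$, Lemma~\ref{ssec:qcartan} lets us write $C$ as a Laurent polynomial with integer coefficients plus a remainder which is $O(q^{-N})$ as $q\to\infty$. The remainder contributes to $\Lambda^\uparrow$ a function holomorphic for $\Re(s/\hbar)>c-N/2$, where $c$ does not depend on $N$. A monomial $q^{-n}$ in position $(i,j)$ contributes $\mathcal T_{ij}(s+n\hbar/2)$, where
\[
\mathcal T_{ij}(s)=-\int\Xi_i(-z)\otimes\Xi_j(z)\,e^{-sz}\,\frac{dz}z.
\]
The function $\exp\mathcal T_{ij}(s)$ is rational by \cite[Prop.~7.5(1)]{AGW}. All these operators commute, so $\RR^{0,\uparrow}$ is meromorphic on $\C$.

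The expansion follows from Watson's lemma applied to \eqref{eq:Lambda}, after rotating the ray within the half--plane $\ve\Re(\hbar z)>0$.
\end{proof}

\begin{rem}
Let $D(q)=(q-q^{-1})\det\bfB(q)$. The series $\mathcal G(s)$ of \cite[\S7.6]{AGW} has Borel transform $D(q)K(z)$. In \cite{AGW}, one removes its first two terms, divides by $D(q)$ and takes the Laplace transform. The terms removed are multiples of $K_{-2}$ and $K_{-1}$. So the result differs from $\Lambda^\eta(s)$ by a function with values in $\C K_{-2}+\C K_{-1}$.
\end{rem}

\subsection{A difference equation}\label{ssec:diff}

\begin{lem}
Let $\omega$ be a bicharacter over the field of meromorphic functions whose action satisfies \ref{R3}. Then, for all $\Psi,\Psi'$,
\[
\prod_n\omega(\Psi,\Psi')(s+n\hbar/2)^{m_n}=1.
\]
\end{lem}

\begin{proof}
For a function $\phi(u)$ and $p=\sum_np_nq^n\in\Z[q^{\pm1}]$, write $\phi^p(u)=\prod_n\phi(u-n\hbar/2)^{p_n}$. By \ref{R3}, the left--hand side is $\omega(\Psi^m,\Psi')$, where $\Psi^m$ has components $\Psi_j^m$. It vanishes on $\h$, because $m(1)=0$. It is enough to write $\Psi^m$ as a product of roots and their inverses, after enlarging $A$.

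Let $M^*$ be the adjugate of $M$, and $\phi_i=\prod_k\Psi_k^{M^*_{ik}}$. This is a ratio of two monic polynomials of the same degree. Over a finite--dimensional extension of $A$, we can write $\phi_i=\prod_l(u-a_{il})/(u-c_{il})$. The $\ell$--weight $\prod_{i,l}\sA_{i,a_{il}}^{-1}\sA_{i,c_{il}}$ vanishes on $\h$, and its $j$th component is $\prod_i\phi_i^{M_{ij}}=\Psi_j^m$.
\end{proof}

\subsection{Proof of Theorem~\ref{ssec:mero}}
Put $\RR^\eta=\RR^+\RR^{0,\eta}\RR^-$. Properties \ref{R1} and \ref{R3}, and parts (2) and (3) of the theorem, follow from Theorem~\ref{ssec:tensor} and Proposition~\ref{ssec:R0}. As in \cite[\S7.1]{GTLW}, the cocycle equation gives
\[
\RR^\eta_{V_1(a)\otimes V_2,V_3}(s)=\RR^\eta_{V_1,V_3}(s+a)\,\RR^\eta_{V_2,V_3}(s)
\]
for $a$ outside a countable set. If $a$ is bounded and $\ve\Re(s/\hbar)\gg0$, both sides are holomorphic in $a$. For the factors $\RR^\pm$, this is seen from the recursion in \cite[\S6.1]{AGW}, which only inverts operators of the form $s-T(a)$ with $T$ polynomial. For $\RR^{0,\eta}$, it holds because $\xi_i(u)^{\pm1}$ acts on a weight space of $V_1(a)\otimes V_2$ as a polynomial in $u,a$ divided by some $P(u-a)P(u)$. So we may put $a=0$. The other half of \ref{R2} is proved in the same way. Thus $\RR^\eta$ is a meromorphic braiding.

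By Theorem~\ref{ssec:class}, any other meromorphic braiding is $\RR^\eta\omega$, with $\omega$ as in Lemma~\ref{ssec:diff}. Suppose that $\omega(\Psi,\Psi')$ has a continuous logarithm $\varphi(s)$ far out on the ray $\ve\hbar\R_{>0}$. By Lemmas \ref{ssec:qcartan} and \ref{ssec:diff}, the $k$th finite difference of $\varphi$ with step $N\hbar/2$ has exponential $1$. It is therefore constant. Hence
\begin{equation}\label{eq:poly}
n\mapsto\varphi(s+\ve nN\hbar/2)\quad\text{is a polynomial on }\Z_{\geq0}.
\end{equation}

If $\RR^\eta\omega$ satisfies the condition in (1), we may take $\varphi$ tending to $0$. By \eqref{eq:poly}, $\varphi$ vanishes on a half--line, so $\omega=1$. This proves uniqueness.

If $\RR^\eta\omega$ tends to $\Id$ along the ray, take $\C$--valued $\Psi,\Psi'$ which do not vanish on $\cC_0$. By \eqref{eq:Lambda}, we may take $\varphi(s)=c\,s\log(\ve s/\hbar)+O(s)$ with $c\neq0$. This contradicts \eqref{eq:poly}, and proves (4).\qed

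\subsection{Proof of Theorem~\ref{ssec:formal}}
The elements $\cC_0,\cC_1$ are central and primitive for the coproduct of \cite{GNW}. So $(E^\eta)^{-1}\RR^\eta$ satisfies \ref{R1} and \ref{R2}, and its expansion
\[
\widehat\RR(s)=\RR^+(s)\exp\Big(\sum_{n\geq0}n!\,K_ns^{-n-1}\Big)\RR^-(s)
\]
is a formal $R$--matrix. By Theorem~\ref{ssec:class}, the formal $R$--matrices are the products of $\widehat\RR$ with the bicharacters of the form $\exp X(s)$, where $X(s)\in s^{-1}(Y^0\otimes Y^0)\fml{s^{-1}}$. Multiplicativity says that the coefficients of $X$, viewed as polynomial functions on $\ft^*\times\ft^*$, are additive in each variable. Equivalently, they lie in $\ft\otimes\ft$.By Lemma~\ref{ssec:z}, triviality on roots then says that they lie in $\fz\otimes\fz$. This proves the first assertion.

If \ref{R3} held, then $\tau_a\otimes\Id$ applied to the coefficient of $s^{-2}$ in $\sum_nn!K_ns^{-n-1}+X(s)$ would have degree at most one in $a$. By \eqref{eq:Ksym}, $(\tau_a\otimes\Id)K_1$ has degree three, with leading coefficient $-K_{-2}/6$. But $\tau_a$ has degree two on $\fz$. This is a contradiction.

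Finally, by Theorem~\ref{ssec:tensor}, the coefficient of $s^{-1}$ in $\widehat\RR\exp X$ has a non--zero component of weight $(-\beta,\beta)$ for every positive real root $\beta$. An element of $Y^{\otimes2}$ has only finitely many components.\qed

\begin{rem}
The hypotheses on the ray and on top weight spaces cannot be dropped. For $z_0=2\pi\sqrt{-1}/\hbar$, the operators $\Xi_i(\pm z_0)$ are central on $\cO$, by \eqref{eq:Xi}. Put $Z=\Xi_i(-z_0)\otimes\Xi_i(z_0)$. Then $\RR^\eta\exp(e^{-sz_0}Z)$ is another meromorphic braiding, and $\widehat\RR\exp(s^{-1}Z)$ is another $R$--matrix over $\C(\!(s^{-1})\!)$.
\end{rem}

\section{Stable envelopes}\label{sec:geom}

In this section we prove Theorem~\ref{ssec:geom}. We begin with an algebraic statement, valid in all the affine types that we consider.

\subsection{A characterization of $\RR^-(s)$}\label{ssec:char}
A representation is \emph{integrable} if the $x_{i,0}^\pm$ act locally nilpotently.

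\begin{prop}
Let $V_1,V_2\in\cO$ be integrable. Let $S(s)$ be a rational, unitriangular operator on $V_1\otimes V_2$ with $S(\infty)=\Id$. If $\Delta'_s(y)=S(s)^{-1}\DD_s(y)S(s)$ is polynomial in $s$ for every $y\in Y$, then $S(s)=\RR^-(s)$.
\end{prop}

\begin{proof}
By the uniqueness in Theorem~\ref{ssec:tensor}, it is enough to show that $\Delta'_s=\Delta_s$ on the generators $\h$, $x^\pm_{i,0}$ and $t_{i,1}$. This is clear for $\h$. Write $S=\Id+S_1s^{-1}+\cdots$ and $\square y=y\otimes1+1\otimes y$. We have
\[
\DD_s(x^\pm_{i,0})=\square x^\pm_{i,0}+O(s^{-1}),\qquad\DD_s(t_{i,1})=\square t_{i,1}+s\,\xi_{i,0}\otimes1.
\]
Polynomiality therefore gives
\[
\Delta'_s(x^\pm_{i,0})=\square x^\pm_{i,0},\qquad\Delta'_s(t_{i,1})=\DD_s(t_{i,1})+[\xi_{i,0}\otimes1,S_1].
\]
The same formulae hold for $\RR^-$ and $\Delta_s$. Let $\rho=\sum_{\beta>0}\rho_\beta$ be the coefficient of $s^{-1}$ in $S-\RR^-$. We must show that $[\xi_{i,0}\otimes1,\rho]=0$.

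Both $S$ and $\RR^-$ intertwine $\square x^\pm_{i,0}$ with $\DD_s(x^\pm_{i,0})$. Comparing coefficients of $s^{-1}$ gives $[\rho,\square x^\pm_{i,0}]=0$, that is,
\[
[\rho_\beta,x^+_{i,0}\otimes1]=-[\rho_{\beta-\alpha_i},1\otimes x^+_{i,0}],\qquad
[\rho_\beta,1\otimes x^-_{i,0}]=-[\rho_{\beta-\alpha_i},x^-_{i,0}\otimes1].
\]
We show by induction on $\beta$ that $\rho_\beta$ commutes with all $x^\pm_{i,0}$ in each factor separately. By the induction hypothesis, the right--hand sides above vanish.

Decompose $V_1\otimes V_2$ into finite--dimensional modules for the $i$th copy of $\mathfrak{sl}_2$, acting on the first factor. Each block of $\rho_\beta$ is then a highest--weight vector of weight $-\beta(h_i)$ in a finite--dimensional module. So if $\rho_\beta\neq0$, then $\beta(h_i)\leq0$ for all $i$. Since $\sum_ia_id_i\beta(h_i)=0$, all $\beta(h_i)$ vanish. A highest or lowest--weight vector of weight zero is invariant. Applying this in both factors completes the induction. In particular, $\rho$ commutes with $\xi_{i,0}\otimes1$.
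\end{proof}

\subsection{Quiver varieties}\label{ssec:quiver}
From now on $\g$ is simply--laced. Orient its Dynkin diagram, and let $\chi(\sv,\sv')=\sum_i\sv_i\sv_i'-\sum_{i\to j}\sv_i\sv'_j$ be the Euler form. Let $\fM(\sw)=\bigsqcup_\sv\fM(\sv,\sw)$ be Nakajima's quiver variety \cite{N1}. Its points are classes of framed representations $(B,I,J)$ of the preprojective algebra with no non--zero $B$--invariant graded subspace in $\ker J$. We write $\cV_i,\cW_i$ for the tautological bundles.

Let $T$ be the product of the framing torus and the group $\C^\times$ which scales $(B,I,J)$. We denote the identity character of $\C^\times$ by $q$, and put $c_1(q)=\hbar/2$. The cohomology $H_T(\fM(\sv,\sw))$ is free of finite rank over $H_T(\mathrm{pt})$ \cite[\S7]{N2}. We define $F(\sw;\sa)$ as the specialization of $\bigoplus_\sv H_T(\fM(\sv,\sw))$ at $(\sa,\hbar)$.

For two sets of tautological bundles, put
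\[
\mathcal N(\cV,\cV')=q\sum_i\big(\cW_i^*\cV_i'+\cV_i^*\cW_i'\big)-q\sum_{i,j}\bfB(q)_{ij}\,\cV_i^*\cV_j'
\]
in $K$--theory, and let $\cU_i=\cW_i-\sum_j\bfB(q)_{ij}\cV_j$. The tangent bundle of $\fM(\sw)$ is $\mathcal N(\cV,\cV)$. The Hecke correspondence $\fP_i\subset\fM(\sv,\sw)\times\fM(\sv+e_i,\sw)$ parametrizes inclusions $\cV\subset\cV'$. It is smooth, with normal bundle $\mathcal N(\cV,\cV')-q^2$, and its projections $p,p'$ are proper; see \cite[\S5]{N1} and \cite[\S5]{N2}. Let $\cL=\cV_i'/\cV_i$. A direct computation gives
\begin{equation}\label{eq:relative}
T\fP_i-p^*T\fM=q\cL^*\cU_i-1,\qquad T\fP_i-p'^*T\fM=-q\cL\,\cU_i^*+q^2,
\end{equation}
where $\cU_i$ is pulled back by $p$.

Put $\nu_i^+=\sw_i+\chi(e_i,\sv)$ and $\nu_i^-=\chi(\sv,e_i)$, so that $\nu_i^++\nu_i^-\equiv\rk\cU_i$ modulo $2$. In our conventions, Varagnolo's theorem \cite{Va} says that the following formulae make $F(\sw;\sa)$ an integrable object of $\cO$:
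\begin{gather*}
x_i^+[f]=-(-1)^{\nu_i^+}p_*\big(f(c_1\cL)\,p'^*(\cdot)\big),\qquad
x_i^-[f]=(-1)^{\nu_i^-}p'_*\big(f(c_1\cL)\,p^*(\cdot)\big),\\
\xi_i(u)=\prod_y\frac{u-y+\hbar/2}{u-y-\hbar/2}.
\end{gather*}
Here $y$ runs over the Chern roots of the virtual bundle $\cU_i$. The summand indexed by $\sv$ has weight $\sum_i(\sw_i\varpi_i-\sv_i\alpha_i)$, for a fixed choice of fundamental weights $\varpi_i$.

\subsection{Localization}\label{ssec:loc}
Let $\sw=\sw^1+\sw^2$ and $X=\fM(\sw)$. Let $T_0\cong\C^\times$ be the subtorus which scales the first summand of the framing. Its fixed locus is $X^{T_0}=\fM(\sw^1)\times\fM(\sw^2)$. The normal bundle is $N_{12}+N_{21}$, where $N_{kl}=\mathcal N(\cV^k,\cV^l)$. The bundle $N_{12}$ has $T_0$--weight $-1$, and $N_{21}=q^2N_{12}^*$.

We specialize along the line $(\sa^1+s,\sa^2,\hbar)$. The cohomology of $X^{T_0}$ then becomes $(F_1\otimes F_2)[s]$, with the Chern roots of $\cV^1$ and $\cW^1$ shifted by $s$. Thus the first factor is the representation $F_1(s)$. For $\{k,l\}=\{1,2\}$, put
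\[
\epsilon_{kl}=(-1)^{\sv^k\cdot\sw^l+\chi(\sv^k,\sv^l)},\qquad\Loc_{kl}(\gamma)=\epsilon_{kl}\,e(N_{kl})^{-1}\,\gamma|_{X^{T_0}}.
\]
Note that $\epsilon_{12}\epsilon_{21}=(-1)^{\rk N_{12}}$. By the localization theorem, $\Loc_{kl}$ is bijective over $\C(s)$.

\begin{lem}
The map $\Loc_{12}$ is a $Y$--linear isomorphism onto $F_1(s)\dten F_2$.
\end{lem}

\begin{proof}
The class $\cU_i$ restricts to $\cU_i^1+\cU_i^2$, which gives the claim for $Y^0$. The fixed locus of $\fP_i$ is the disjoint union of $\fP_i(\sw^1)\times\fM(\sw^2)$ and $\fM(\sw^1)\times\fP_i(\sw^2)$. Consider the part on which $\cL$ belongs to the factor $k$, and let $l$ be the other index. By \eqref{eq:relative} and the localization formula, restricting $p_*$ to fixed points introduces the factor $e(q\cL^*\cU_i^l)^{-1}$. Restricting $p'_*$ introduces the factor $e(q\cL\,\cU_i^{l*})$. Moreover,
\[
p'^*N_{12}-p^*N_{12}=
\begin{cases}
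q\cL^*\cU_i^2&\text{if }k=1,\\
q\cL\,\cU_i^{1*}&\text{if }k=2,
\end{cases}
\qquad
\frac{e(q\cL\,\cU_i^{l*})}{e(q\cL^*\cU_i^l)}=(-1)^{\rk\cU_i^l}\,\xi_i^{(l)}(c_1\cL).
\]
The numbers $\nu_i^\pm$ are additive in $(\sv,\sw)$. So, without the sign $\epsilon_{12}$, the map $\Loc_{12}$ would carry $x_i^\pm[f]$ to the expression \eqref{eq:drinfeld}, with the first summand multiplied by $(-1)^{\nu_i^+(\sv^2,\sw^2)}$ and the second by $(-1)^{\nu_i^-(\sv^1)}$. These are exactly the signs by which $\epsilon_{12}$ changes when $e_i$ is added to $\sv^1$ and to $\sv^2$, respectively.
\end{proof}

\subsection{The stable envelope}\label{ssec:stab}
For a component $Z$ of $X^{T_0}$, let $\Attr(Z)$ be the set of points whose limit under $t\in T_0$, as $t\to0$, lies in $Z$. It is an affine bundle over $Z$, with normal bundle $N_{12}$ along $Z$. The union $\fT$ of these sets is closed in $X$ \cite{N3}. Let $\preceq$ be the order on components generated by $Z'\preceq Z$ whenever $Z'$ meets the closure of $\Attr(Z)$.

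By \cite[Thm.~3.3.4]{MO}, there is a unique $H_T(\mathrm{pt})$--linear map $\Stab_{12}\colon H_T(X^{T_0})\to H_T(X)$ with the following properties, for $\gamma\in H_{T/T_0}(Z)$:
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} $\Stab_{12}(\gamma)$ is supported on $\bigcup_{Z'\preceq Z}\Attr(Z')$;
\item\label{S2} $\Stab_{12}(\gamma)|_Z=\epsilon_{12}\,e(N_{12})\,\gamma$;
\item\label{S3} for $Z'\prec Z$, the degree of $\Stab_{12}(\gamma)|_{Z'}$ along $T_0$ is less than $\frac12\operatorname{codim}Z'$.
\end{enumerate}
The map $\Stab_{21}$ is defined by exchanging the indices $1$ and $2$. The classes $\epsilon_{12}e(N_{12})$ and $\epsilon_{21}e(N_{21})$ have the same leading term in $s$, so the two maps use the same polarization. A different polarization conjugates $\RMO$ by a sign on each component.

\begin{lem}
The operator $S(s)=\Loc_{12}\circ\Stab_{12}$ is rational and unitriangular, and $S(\infty)=\Id$. For every $y\in Y$, the operator $S(s)^{-1}\DD_s(y)S(s)$ is polynomial in $s$.
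\end{lem}

\begin{proof}
A point of $\Attr(Z)$ is an extension of a stable representation framed by $\cW^2$ by one framed by $\cW^1$. So $\sv^1$ is the dimension vector of the largest $B$--invariant subspace which $J$ maps to $\cW^1$. This is upper semicontinuous, so $\sv^1$ increases as one descends in the order $\preceq$. By \ref{S1} and \ref{S2}, $S$ is unitriangular. The class $e(N_{12})$ has degree $\frac12\operatorname{codim}Z'$ in $s$ on $Z'$, with leading coefficient $\pm1$. So $S(\infty)=\Id$ by \ref{S3}.

We claim that the image of $\Stab_{12}$ consists of all classes supported on $\fT$. Fix $\sv$, and let $\fT_d\subset\fT$ be the closed subset where $|\sv^1|\geq d$. Let $\Gamma$ be supported on $\fT_d$. Outside $\fT_{d+1}$, it is the push--forward of classes $\gamma_Z\in H_T(\Attr Z)=H_T(Z)$, for the components with $|\sv^1|=d$. Then $\Gamma|_Z=e(N_{12})\gamma_Z$, and $e(N_{12})$ is not a zero divisor. Hence $\Gamma-\sum_Z\epsilon_{12}\Stab_{12}(\gamma_Z)$ is supported on $\fT_{d+1}$. The claim follows by descending induction on $d$.

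The maps $p,p'$ are proper and equivariant. So a point of $\fP_i$ has a limit as $t\to0$ if and only if its image under either of them does. Thus $p^{-1}\fT=p'^{-1}\fT$, and the operators $x_i^\pm[f]$ preserve the classes supported on $\fT$. Therefore $y\circ\Stab_{12}=\Stab_{12}\circ\,y'$ for an endomorphism $y'$ of $(F_1\otimes F_2)[s]$. By Lemma~\ref{ssec:loc}, $y'=S^{-1}\DD_s(y)S$.
\end{proof}

\subsection{Proof of parts (1) and (2) of Theorem~\ref{ssec:geom}}
Proposition~\ref{ssec:char} and Lemma~\ref{ssec:stab} give $\Loc_{12}\circ\Stab_{12}=\RR^-(s)$. By Lemma~\ref{ssec:loc}, $\Stab_{12}(s)$ is $Y$--linear on $F_1(s)\otimes F_2$ for generic $s$, and hence for all $s$. This proves (1).

Exchanging the two indices gives $\Loc_{21}\circ\Stab_{21}=\RR^-_{21}(-s)$. Therefore
\begin{equation}\label{eq:gauss}
\RMO(s)=\RR^+(s)\cdot\frac{\epsilon_{12}\,e(N_{12})}{\epsilon_{21}\,e(N_{21})}\cdot\RR^-(s).
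\end{equation}
Let $n$ run over the Chern roots of $N_{12}$ at $s=0$. The roots of $N_{12}$ and $N_{21}$ at $s$ are then $n-s$ and $s-n+\hbar$. So the middle factor of \eqref{eq:gauss} is $\prod_n(s-n)/(s-n+\hbar)$.

It remains to compute $\RR^{0,\eta}$. For a virtual bundle with Chern roots $y$, write $\operatorname{ch}_z=\sum_ye^{yz}$. The formula for $\xi_i(u)$ gives $\Xi_i(z)=(q-q^{-1})\operatorname{ch}_z\cU_i$. Hence
\[
K(z)=\frac{q-q^{-1}}z\sum_{i,j}\bfB(q)^{-1}_{ij}\operatorname{ch}_z\big(\cU_i^{1*}\cU_j^2\big).
\]
Substituting the definition of $\cU_i$, we find
\[
K(z)=\frac{q-q^{-1}}z\sum_{i,j}\bfB(q)^{-1}_{ij}\operatorname{ch}_z\big(\cW_i^{1*}\cW_j^2\big)-\frac{1-e^{-\hbar z}}z\operatorname{ch}_zN_{12}.
\]
The first term is a scalar, and the second vanishes on $1\otimes1$. So the first term contributes $\mathfrak f^\eta(s)$ to $\RR^{0,\eta}(s)$. By Frullani's integral, the second contributes to $\Lambda^\eta(s)$ the sum
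\[
-\sum_n\int\big(e^{-(s-n)z}-e^{-(s-n+\hbar)z}\big)\frac{dz}z=\sum_n\log\frac{s-n}{s-n+\hbar},
\]
for either ray. Thus $\RR^{0,\eta}(s)$ is $\mathfrak f^\eta(s)$ times the middle factor of \eqref{eq:gauss}, and $\RR^\eta=\mathfrak f^\eta\,\RMO$.

The coefficients $K_{-2}$ and $K_{-1}$ act by scalars, since the second term of $K(z)$ is regular at $z=0$. By Remark~\ref{ssec:R0}, the operators of \cite{AGW} are therefore scalar multiples of $\RR^\eta_{F_1,F_2}$. This proves (2).\qed

\subsection{Proof of part (3) of Theorem~\ref{ssec:geom}}
By (2), it is enough to show that $\Stab_{21}$ is invertible at every $s$ outside the stated set. Let $\fT'\subset X$ be the set of points which have a limit under $T_0$ as $t\to\infty$. As in Lemma~\ref{ssec:stab}, $\Stab_{21}$ is injective, and its image is the kernel of $H_T(X)\to H_T(X\smallsetminus\fT')$. By the localization theorem, it is invertible at $s$ provided that $\fT'$ contains all zeros of the vector field $(\sa^1+s,\sa^2,\hbar)\in\operatorname{Lie}T$.

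Each $\fM(\sv,\sw)$ is projective over an affine variety whose functions are generated by traces of cycles and by the entries of the maps $JB\cdots BI$ \cite{Lu}. So $\fT'$ is the locus where all entries of these maps from $\cW^2$ to $\cW^1$ vanish. Consider such an entry, for a product of $k\geq2$ arrows. It can be non--zero at a zero of the vector field only if its weight vanishes, that is, if $\sa^1_p+s-\sa^2_{p'}+k\hbar/2=0$ for some $p,p'$. This proves the claim about poles. The last assertion follows, since $\mathfrak f^\uparrow(s)$ is holomorphic on a half--plane.\qed

\begin{thebibliography}{GTLW}

\bibitem[AGW]{AGW} A. Appel, S. Gautam and C. Wendlandt, \emph{The $R$--matrix of the affine Yangian}, arXiv:2309.02377.

\bibitem[BD]{BD} T. M. Botta and B. Davison, \emph{Okounkov's conjecture via BPS Lie algebras}, arXiv:2312.14008.

\bibitem[CM]{CM} V. Chari and A. Moura, \emph{Characters and blocks for finite--dimensional representations of quantum affine algebras}, Int. Math. Res. Not. (2005), 257--298.

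\bibitem[Dr]{Dr} V. G. Drinfeld, \emph{Hopf algebras and the quantum Yang--Baxter equation}, Soviet Math. Dokl. \textbf{32} (1985), 254--258.

\bibitem[EM]{EM} P. Etingof and A. Moura, \emph{Elliptic central characters and blocks of finite dimensional representations of quantum affine algebras}, Represent. Theory \textbf{7} (2003), 346--373.

\bibitem[GTL1]{GTL1} S. Gautam and V. Toledano Laredo, \emph{Yangians, quantum loop algebras, and abelian difference equations}, J. Amer. Math. Soc. \textbf{29} (2016), 775--824.

\bibitem[GTL2]{GTL2} S. Gautam and V. Toledano Laredo, \emph{Meromorphic tensor equivalence for Yangians and quantum loop algebras}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{125} (2017), 267--337.

\bibitem[GTLW]{GTLW} S. Gautam, V. Toledano Laredo and C. Wendlandt, \emph{The meromorphic $R$--matrix of the Yangian}, Progr. Math. \textbf{340}, Birkh\"auser, 2021, 201--269.

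\bibitem[GNW]{GNW} N. Guay, H. Nakajima and C. Wendlandt, \emph{Coproduct for Yangians of affine Kac--Moody algebras}, Adv. Math. \textbf{338} (2018), 865--911.

\bibitem[He]{He} D. Hernandez, \emph{Stable maps, $Q$--operators and category $\cO$}, Represent. Theory \textbf{26} (2022), 179--210.

\bibitem[KT]{KT} S. Khoroshkin and V. Tolstoy, \emph{Yangian double}, Lett. Math. Phys. \textbf{36} (1996), 373--402.

\bibitem[Le]{Le} S. Levendorski\u{\i}, \emph{On PBW bases for Yangians}, Lett. Math. Phys. \textbf{27} (1993), 37--42.

\bibitem[Lu]{Lu} G. Lusztig, \emph{On quiver varieties}, Adv. Math. \textbf{136} (1998), 141--182.

\bibitem[MO]{MO} D. Maulik and A. Okounkov, \emph{Quantum groups and quantum cohomology}, Ast\'erisque \textbf{408} (2019).

\bibitem[Mc]{Mc} M. McBreen, \emph{Quantum cohomology of hypertoric varieties and geometric representations of Yangians}, Ph.D. thesis, Columbia University, 2013.

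\bibitem[N1]{N1} H. Nakajima, \emph{Quiver varieties and Kac--Moody algebras}, Duke Math. J. \textbf{91} (1998), 515--560.

\bibitem[N2]{N2} H. Nakajima, \emph{Quiver varieties and finite dimensional representations of quantum affine algebras}, J. Amer. Math. Soc. \textbf{14} (2001), 145--238.

\bibitem[N3]{N3} H. Nakajima, \emph{Quiver varieties and tensor products}, Invent. Math. \textbf{146} (2001), 399--449.

\bibitem[Ne1]{Ne1} A. Negu\c{t}, \emph{Quantum loop groups and $K$--theoretic stable envelopes}, arXiv:2303.12041.

\bibitem[Ne2]{Ne2} A. Negu\c{t}, \emph{A new new coproduct on quantum loop algebras}, arXiv:2602.01130.

\bibitem[SV]{SV} O. Schiffmann and E. Vasserot, \emph{Cohomological Hall algebras of quivers and Yangians}, arXiv:2312.15803.

\bibitem[Va]{Va} M. Varagnolo, \emph{Quiver varieties and Yangians}, Lett. Math. Phys. \textbf{53} (2000), 273--283.

\bibitem[VV]{VV} M. Varagnolo and E. Vasserot, \emph{Standard modules of quantum affine algebras}, Duke Math. J. \textbf{111} (2002), 509--533.

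\bibitem[Zh]{Zh} T. Zhu, \emph{Maulik--Okounkov quantum loop groups and Drinfeld double of preprojective $K$--theoretic Hall algebras}, arXiv:2511.02161.

\end{thebibliography}

\end{document}
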